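\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cK{\mathcal K}\def\cE{\mathcal E}\def\cP{\mathcal P}
\def\cV{\mathcal V}\def\cF{\mathcal F}\def\cG{\mathcal G}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\title{A central limit theorem centered at the population cost\\
for unregularized optimal transport in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for smooth positive densities on the flat torus of any dimension $d\ge4$, the bias of the empirical quadratic transportation cost has an expansion in powers of $n^{-2/d}$ with a remainder of smaller order than $n^{-1/2}$. As a consequence, an explicit linear combination of transportation costs between subsamples is asymptotically Gaussian at rate $\sqrt n$ around the population cost, in both the one-sample and the two-sample problem. This gives confidence intervals for the Wasserstein distance without regularization or density estimation. The proof rests on showing that semidiscrete potentials have $d-2$ integrable derivatives with respect to deformations of the sample.
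\end{abstract}

\section{Introduction.}
Transportation costs are routinely computed from samples, and one would like to report them with a confidence interval. For probabilities $P$ and $Q$, the quadratic cost is
\[
S(P,Q)=\min_{\pi\in\Pi(P,Q)}\int\tfrac12|x-y|^2\,d\pi(x,y).
\]
Adding the penalty $\epsilon H(\pi|P\times Q)$ gives the entropic cost $S_\epsilon$, for which the problem is solved. Mena and Niles-Weed \cite{MN} proved that $S_\epsilon(P_n,Q)$ has Gaussian fluctuations around its mean. Del Barrio, Gonz\'alez-Sanz, Loubes and Niles-Weed \cite{BGLN} then showed that the bias is $o(n^{-1/2})$, so that $\sqrt n(S_\epsilon(P_n,Q)-S_\epsilon(P,Q))$ is asymptotically Gaussian in any dimension, for each fixed $\epsilon>0$.

For $\epsilon=0$ only the first half of this program is available. The fluctuations around the mean are still Gaussian \cite{BL,GGCN}. However, for $d\ge5$ the bias is $O(n^{-2/d})$, and this order cannot be improved \cite{Chi,MNW}. Gaussian limits centered at $S(P,Q)$ are known when $d\le3$, or when one measure has low-dimensional support \cite{HKMS,MBNW}; see the survey \cite{Sur}. In higher dimension, the existing remedy for smooth measures is to replace the empirical measures by density estimators and to solve a continuous transport problem \cite{MBNW}.

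Little is known about the structure of the bias. Its leading constant exists when $P=Q$ is uniform \cite{GT}, a case whose fluctuations were recently determined in \cite{FM,Feng}. For distinct measures, Xu \cite{Xu} obtained a precise expansion in dimension two. When $d\ge5$ and $P\ne Q$, we know of no earlier work that describes the bias to the accuracy $n^{-1/2}$ required for inference.

We obtain such a description in every dimension. If $P$ and $Q$ have smooth positive densities on the flat torus $\T^d$, $d\ge4$, then for every $\varepsilon>0$
\begin{equation}\label{intro1}
\E S(P_n,Q)=S(P,Q)+\sum_{j=1}^{\lfloor d/4\rfloor}b_j\,n^{-2j/d}+O\big(n^{-\frac12-\frac1{2d}+\varepsilon}\big).
\end{equation}
The coefficients depend on $P$ and $Q$, but the exponents do not. The bias can therefore be removed by extrapolation in the sample size. We construct a linear combination $\hat S$ of ordinary empirical costs, with explicit weights, such that
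\begin{equation}\label{intro2}
\sqrt n\big(\hat S-S(P,Q)\big)\xrightarrow{w}N\big(0,\Var_P(\psi_0)\big),
\end{equation}
where $\psi_0$ is the optimal potential. This is the analogue for $\epsilon=0$ of the main theorem of \cite{BGLN}, and it also holds for two samples.

The extrapolation itself is the generalized jackknife \cite{SGO}. It has been used for nearest neighbor entropy estimators, whose bias has the same form \cite{BSY}, and extrapolation in $\epsilon$ was studied in \cite{Chi}. The difficulty lies in \eqref{intro1}: the cost is a nonlocal and nonsmooth function of the sample, and the number of terms grows with $d$.

Our proof has two main ingredients. First, the volume of a Laguerre cell loses smoothness only when several sample points are nearly affinely dependent. Such configurations have high codimension, and this lets us differentiate the potentials $d-2$ times in $L^1$. Second, we penalize local averages of the potential. The penalized problem is local, and yet its solution is almost optimal for the original problem. Near any point, an affine change of variables turns the penalized problem into a small deformation of one universal model, and Taylor's formula in that model yields \eqref{intro1}.

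Several tools are adapted from other work. We use the linearization of the Monge--Amp\`ere equation as in \cite{AST,GHO}, and the graph Laplacian of the Laguerre diagram from \cite{KMT}, which \cite{Feng} applied to random matching. The comparison with a constant coefficient operator follows the pattern of large-scale regularity in homogenization \cite{AKM}. Localization by constraining local averages is familiar from numerical homogenization \cite{MP}. The two-sample case relies on an identity from \cite{Xu}.

Section~\ref{sec:prelim} collects background results. Section~\ref{sec:clt} states the expansion and deduces the central limit theorem. Section~\ref{sec:lag} contains deterministic estimates for Laguerre diagrams, and Section~\ref{sec:screen} applies them to the penalized problem. The expansion is proved in Section~\ref{sec:bias}. We close with some comments on implementation.

\section{Preliminaries on transportation costs}\label{sec:prelim}
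Throughout, $d\ge4$, $\T^d=\R^d/\Z^d$ and $\T_R=\R^d/R\Z^d$. Functions, measures and couplings on a torus are identified with their periodic lifts. We use $S(\mu,\nu)$ for any two measures of equal mass, and write $W_\infty(\mu,\nu)$ for the least maximal displacement of a coupling. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$.

Let $\cV$ be the set of convex $\Phi$ such that $\Phi-\frac12|\cdot|^2$ is periodic. Put $\psi_\Phi=\frac12|\cdot|^2-\Phi$ and $\varphi_\Phi=\frac12|\cdot|^2-\Phi^*$. Then $\frac12|x-y|^2-\varphi_\Phi(x)-\psi_\Phi(y)\ge0$. When $x=\nabla\Phi(y')$, this quantity equals
\[
D_\Phi(y,y')=\Phi(y)-\Phi(y')-\nabla\Phi(y')\cdot(y-y').
\]
Optimal potentials can always be taken of this form. They are unique up to constants when one measure has a positive density, and are then the first variations of the cost \cite[Section 7.2]{San}.

We assume that $P$ and $Q$ have positive densities $p,q\in C^\infty(\T^d)$. By \cite{CE}, there is a smooth uniformly convex $\Phi_0\in\cV$ with $(\nabla\Phi_0)_\#P=Q$. We write $\psi_0,\varphi_0$ for its potentials.

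For a finite set $Y$ and $f:Y\to\R$, the Laguerre cell $C_y(f)$ is the set of $x$ for which $y$ minimizes $\frac12|x-y|^2-f(y)$. Let $T_f=y$ on $C_y(f)$. The cells are convex, and
\begin{equation}\label{mink}
C_y\big((1-t)f_0+tf_1\big)\supset(1-t)C_y(f_0)+tC_y(f_1),
\end{equation}
since the defining inequalities are affine in $(x,f)$. If $Y$ is $\delta$-dense and $f$ is $\delta$-Lipschitz, then $C_y(f)\subset B(y,3\delta)$. For a smooth density $\rho$ and points in general position, the derivative of $\sum_y\zeta(y)\int_{C_y(f)}\rho$ in the direction $g$ is \cite{KMT}
\begin{equation}\label{hess}
H_{f,\rho}(g,\zeta)=\sum_{\{y,y'\}}\frac{\int_{C_y\cap C_{y'}}\rho\,d\mathcal H^{d-1}}{|y-y'|}\,(g(y)-g(y'))(\zeta(y)-\zeta(y')).
\end{equation}

Fix a smooth radial probability density $K$ supported in the unit ball, and let $K_\varrho=\varrho^{-d}K(\cdot/\varrho)$. The mean zero Green function $\cG$ of $-\Delta$ on $\T_R$ satisfies
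\[
|\nabla^j(K_\varrho*\cG)(x)|\le C_j(\varrho+|x|)^{2-d-j},\qquad j\ge0,\quad 1\le\varrho\le R.
\]
We set $G=K*\cG$ and $\Gamma(x)=(1+|x|)^{-d}$.

\begin{Lemma}\label{gap}
(i) If $\rho_0,\rho_1\ge\gamma>0$ are smooth densities of equal mass on a flat torus, then
$W_\infty(\rho_0,\rho_1)\le\gamma^{-1}\|\nabla\Delta^{-1}(\rho_1-\rho_0)\|_\infty$.

(ii) Let $\Phi\in\cV$, let $\rho$ be a bounded density on $\T^d$ and let $\mu=(\nabla\Phi^*)_\#\rho$. For any $\nu$ of the same mass,
\[
0\le S(\mu,\nu)-\int\psi_\Phi\,d\mu-\int\varphi_\Phi\,d\nu\le C\|\rho\|_\infty W_\infty(\rho,\nu)^2.
\]
\end{Lemma}
\begin{proof}
For (i), use Moser's flow, with velocity $\nabla\Delta^{-1}(\rho_0-\rho_1)/((1-t)\rho_0+t\rho_1)$.

For (ii), let $F=\Phi^*$ and $\delta=W_\infty(\rho,\nu)$. Couple $x\sim\rho$ with $x'\sim\nu$ within distance $\delta$, and send $x'$ to $\nabla F(x)$. The gap is at most the integral of $D_F(x',x)$. This function is convex and nonnegative in $x'$, so its maximum on $B(x,\delta)$ is at most $C$ times its average on $B(x,2\delta)$. That average is the average of $F$ minus $F(x)$. Since $F-\frac12|\cdot|^2$ is periodic, its integral in $x$ is at most $2\delta^2$.
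\end{proof}

The next bound is in the spirit of \cite{GHO}.

\begin{Lemma}\label{sup}
Let $R$ be large and let $\rho$ be a density on $\T_R$ with $\|\rho-1\|_\infty\le R^{-1/2}$. If $W_\infty(\rho,\mu)\le\delta$ with $1\le\delta\le\sqrt R$, then the optimal map $x+v(x)$ from $\rho$ to $\mu$ satisfies $\|v\|_\infty\le C\delta\log R$.
\end{Lemma}
\begin{proof}
Let $\pi$ be the optimal coupling and $(\varphi,\psi)$ its potentials, so that $v=-\nabla\varphi$. Let $\pi'$ be a coupling with $|x-y|\le\delta$. We may assume $D=\|v\|_\infty\ge\delta$.

Monotonicity gives $v(x)\cdot(x-x_0)\ge v(x_0)\cdot(x-x_0)-|x-x_0|^2$. Taking $|v(x_0)|\ge D/2$ and $x$ near $x_0+v(x_0)/8$, we find a ball of radius $cD$ on which $|v|\ge cD$. In particular $D^{d+2}\le CR^d\delta^2$, so $D=o(R)$.

For a large constant $A$, put $\varrho=AD$, $\ell=A^2D$ and $w_z=\ell^{-d}e^{-|\cdot-z|/\ell}$. The norm $\|F\|_*^2=\sup_z\int_{\R^d}F^2w_z$ is translation invariant, so Young's inequality holds for it. Also $E:=\|v\|_*\ge cA^{-d}D$.

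For every $\zeta$ we have
\[
\int(\zeta(x+v)-\zeta(x))\rho\,dx=\int(\zeta(y)-\zeta(x))\,d\pi'.
\]
Take $\zeta=\partial_i(K_\varrho*\cG)(\cdot-z)$, for which $\int\nabla\zeta\cdot v=-K_\varrho*v_i(z)$. Taylor's formula and the bounds on $\cG$ give
\[
\|K_\varrho*v\|_*\le C(D/\varrho+R^{-1/2}\log R)E+C\delta\log R\le C(E/A+\delta\log R).
\]
Now $\|\varphi-K_\varrho*\varphi\|_*\le\varrho E$. The Poincar\'e inequality for $w_z$, applied to $K_\varrho*\varphi$, therefore provides constants $c_z$ with
\[
\Big(\int(\varphi-c_z)^2w_z\Big)^{1/2}\le C\ell\,(E/A+\delta\log R).
\]
Integrate $\frac12|x-y|^2-\varphi(x)-\psi(y)$ against $w_z(y)$. The result is zero under $\pi$ and nonnegative under $\pi'$. As the marginals agree,
\[
\int\tfrac12|x-y|^2w_z(y)\,d(\pi-\pi')\le\int(w_z(y)-w_z(x))(\varphi(x)-c_z)\,d(\pi-\pi').
\]
Hence $E^2\le C\delta^2+C(E+\delta)(E/A+\delta\log R)$. For $A$ large this gives $E\le C\delta\log R$.
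\end{proof}

Finally, we recall Xu's identity \cite[Theorem 2]{Xu}. Given $N$ integrable cost functions, not necessarily distinct, consider the optimal assignment of $N$ independent points of law $Q$ to them. Its expected average cost equals the expected optimal cost of allocating $Q$ to the $N$ labels with Dirichlet$(1,\dots,1)$ masses. Repeating each point of a sample $X_1,\dots,X_n$ from $P$ exactly $k$ times, we obtain
\begin{equation}\label{xu}
\E S(P_n,Q_{kn})=\E S\Big(\frac{\sum_{i\le n}\omega_i\delta_{X_i}}{\sum_{i\le n}\omega_i},Q\Big),
\end{equation}
where the $\omega_i$ are independent Gamma variables with shape $k$ and mean one. We include the case $k=\infty$ by setting $Q_\infty=Q$ and $\omega_i=1$. The one-sample results do not use \cite{Xu}.

\section{A central limit theorem with the natural centering}\label{sec:clt}
Let $J=\lfloor d/4\rfloor$. The following expansion is the main result of the paper. It is proved in Section~\ref{sec:bias}.

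\begin{Theorem}\label{bias}
Let $d\ge4$, let $P,Q$ have smooth positive densities on $\T^d$, and let $0<\varepsilon<1/(2d)$. There is a constant $C=C(P,Q,\varepsilon)$ with the following property. For each $k\in\{1,2,\dots,\infty\}$ there are $b_1,\dots,b_J\in[-C,C]$ such that, for all $n$ with $(\log n)^2\le k$,
\[
\Big|\E S(P_n,Q_{kn})-S(P,Q)-\sum_{j=1}^Jb_jn^{-2j/d}\Big|\le Cn^{-\frac12-\frac1{2d}+\varepsilon}.
\]
\end{Theorem}

The case $k=\infty$ is \eqref{intro1}. We now define the estimator. Let $\ell=1,\dots,J+1$.

In the one-sample problem, put $n_\ell=\lfloor n/\ell\rfloor$. Form as many disjoint blocks of $n_\ell$ observations as possible, and let $T_\ell$ be the average of the costs between their empirical measures and $Q$.

In the two-sample problem, with samples of sizes $n$ from $P$ and $m$ from $Q$, put $k=\lceil\log^2(n+m)\rceil$ and $n_\ell=\lfloor m/(k\ell)\rfloor$. Cut the first sample into blocks of size $n_\ell$ and the second into blocks of size $kn_\ell$. Let $T_\ell$ be the average empirical cost over all pairs formed by one block of each sample.

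In both cases set
\[
\hat S=\sum_{\ell=1}^{J+1}\gamma_\ell T_\ell,\qquad\gamma_\ell=\prod_{i\ne\ell}\frac{n_i^{-2/d}}{n_i^{-2/d}-n_\ell^{-2/d}}.
\]

\begin{Theorem}\label{clt}
Let $d\ge4$ and let $P,Q$ have smooth positive densities on $\T^d$. In the one-sample problem, \eqref{intro2} holds. In the two-sample problem, if $n/(n+m)\to\lambda\in(0,1)$, then
\[
\sqrt{\frac{nm}{n+m}}\big(\hat S-S(P,Q)\big)\xrightarrow{w}N\big(0,(1-\lambda)\Var_P(\psi_0)+\lambda\Var_Q(\varphi_0)\big).
\]
\end{Theorem}
\begin{proof}
The $\gamma_\ell$ are Lagrange interpolation weights. They remain bounded, their sum is one, and $\sum_\ell\gamma_\ell n_\ell^{-2j/d}=0$ for $1\le j\le J$. Since $n_\ell$ is at least of order $n/\log^2n$, Theorem~\ref{bias} gives $\E\hat S-S(P,Q)=o(n^{-1/2})$.

For the fluctuations we argue as in \cite{BL}. Let $P',Q'$ be the empirical measures of the observations used in $T_\ell$, and put $Z=T_\ell-P'\psi_0-Q'\varphi_0$. Replace one $X_i$ by an independent copy, and consider a pair of blocks containing it. By duality, the cost of this pair minus its linear term changes by at most
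\[
n_\ell^{-1}\max\{\osc(\psi-\psi_0),\osc(\psi'-\psi_0)\},
\]
where $\psi,\psi'$ are optimal potentials before and after the change. These oscillations are bounded and tend to zero in probability. Indeed, the potentials are equi-Lipschitz, and each limit point is optimal for $(P,Q)$.

After averaging over the blocks, the mean square change of $Z$ is $o(n^{-2})$. The same holds for the second sample, so $\Var Z=o(n^{-1})$ by the Efron--Stein inequality. The fraction of unused observations tends to zero. Thus
\[
\hat S-S(P,Q)=(P_n-P)\psi_0+(Q_m-Q)\varphi_0+o_{L^2}(n^{-1/2}),
\]
without the second term in the one-sample case.
\end{proof}

The limiting variances are positive when $P\ne Q$. By the convergence of potentials just used, they are consistently estimated by the sample variances of the empirical potentials. In the one-sample case, for example, let $\psi_n$ be optimal for $S(P_n,Q)$ and let $\hat\sigma_n^2=\Var_{P_n}(\psi_n)$. Then $[\hat S\pm z_{1-\alpha/2}\hat\sigma_n/\sqrt n]$ is a confidence interval for $S(P,Q)$ of asymptotic level $1-\alpha$.

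\section{Estimates for Laguerre diagrams}\label{sec:lag}
From now on $R$ is a large integer and $M=(\log R)^4$. Our first goal is to invert the operator \eqref{hess} with only logarithmic losses.

Let $Y\subset\T_R$ be in general position, with at most $M$ points in each unit ball. Let $f_t=(1-t)f_0+tf_1$ be weights and let $\rho_t$ be smooth densities, $0\le t\le1$. We assume that, for all $y$ and $t$,
\begin{equation}\label{reg}
\emptyset\ne C_y(f_t)\subset B(y,M),\qquad\max_{t\in\{0,1\}}|C_y(f_t)|\ge\frac1M,\qquad\|\rho_t-1\|_\infty\le R^{-1/2}.
\end{equation}
Put $A=\int_0^1H_{f_t,\rho_t}\,dt$ and $\bar g=\int_0^1g\circ T_{f_t}\,dt$. The edge weights $A_{yy'}$ of $A$ vanish if $|y-y'|>2M$, and $A_{yy'}|y-y'|\le M^C$.

For $i\in\Z^d/R\Z^d$, let $\Omega_g(i)$, $|g|(i)$ and $\Lip_g(i)$ be the oscillation, the largest absolute value and the Lipschitz constant of $g$ on $Y\cap B(i,10M)$. We write $\|F\|_s=(R^{-d}\sum_i|F(i)|^s)^{1/s}$, and $s'$ for the conjugate exponent. Changing the radius $10M$ by a bounded factor changes the norms of these functions by a factor of at most $M^C$.

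\begin{Proposition}\label{lin}
Under \eqref{reg}, for $1\le s\le\infty$ and every $g:Y\to\R$,
\[
\|\Omega_g\|_s\le M^C\sup\{R^{-d}A(g,\zeta):\|\Omega_\zeta\|_{s'}\le1\}.
\]
If $f_0=f_1$, the same bound holds for $\|\Lip_g\|_s$.
\end{Proposition}
\begin{proof}
By the Hahn--Banach theorem there is $\beta\ge0$, with $\|\beta\|_s$ equal to the supremum, such that $|A(g,\zeta)|\le\sum_i\beta(i)\Omega_\zeta(i)$ for all $\zeta$.

\emph{Step 1: a local Poincar\'e inequality.}
By \eqref{mink}, all cells have volume at least $c/M$ for $t\in[\frac14,\frac34]$. Apply the Poincar\'e inequality for functions of bounded variation to $g\circ T_{f_t}$ on $B(i,11M)$. Its variation is the sum of the facet areas times the jumps of $g$. Integrating in $t$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{poinc}
\Omega_g(i)^2\le M^C\sum_{y,y'\in B(i,12M)}A_{yy'}(g(y)-g(y'))^2.
\end{equation}

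\emph{Step 2: comparison with the Laplacian.}
Let $A^\circ$ be the form $A$ with $\rho_t\equiv1$. The facet between $y$ and $y'$ has unit normal $e=(y'-y)/|y'-y|$. For smooth $F$, the quotient $(F(y')-F(y))/|y'-y|$ is a value of $e\cdot\nabla F$ within distance $M$ of every point of the facet. The divergence theorem on each cell thus gives
\[
\Big|A^\circ(g,F)+\int\bar g\,\Delta F\Big|\le M^C\sum_i\Omega_g(i)\sup_{B(i,10M)}|\nabla^2F|.
\]
Moreover, $|(A-A^\circ)(g,F)|\le M^CR^{-1/2}\sum_i\Omega_g(i)\sup_{B(i,10M)}|\nabla F|$.

Define $g_\circ(x)=A^\circ(g,G(\cdot-x))+R^{-d}\int\bar g$, and recall that $-\Delta G=K-R^{-d}$. The first bound compares $g_\circ$ with $K*\bar g$. The second, applied to $\nabla G$, controls $\nabla g_\circ$. We get
\begin{equation}\label{repr}
|g-g_\circ(i)|(i)\le M^C\,\Gamma*\Omega_g(i),\qquad|\nabla g_\circ|\le M^C\,\Gamma*(\beta+R^{-1/2}\Omega_g).
\end{equation}

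\emph{Step 3: an energy estimate.}
For any functions $\chi$ and $\tilde g$ on $Y$,
\begin{equation}\label{ims}
A(\chi\tilde g,\chi\tilde g)=A(\tilde g,\chi^2\tilde g)+\sum_{\{y,y'\}}A_{yy'}\tilde g(y)\tilde g(y')(\chi(y)-\chi(y'))^2.
\end{equation}
Fix $i_0$ and $\ell\ge100M$. Let $\chi$ be a cutoff between $B(i_0,\ell)$ and $B(i_0,2\ell)$, and let $\tilde g=g-g_\circ(i_0)$. On $B(i_0,3\ell)$ we have $\Omega_{\chi^2\tilde g}\le\Omega_g+CM|\tilde g|/\ell$. Hence \eqref{poinc} and \eqref{ims} give
\[
\sum_{B(i_0,\ell/2)}\Omega_g^2\le M^C\sum_{B(i_0,3\ell)}\big(\ell^{-2}|\tilde g|^2+\ell^{-2}\Omega_g^2+\ell^2\beta^2\big).
\]
Let $N(F)$ be the $\|\cdot\|_s$ norm of $i_0\mapsto(\sum_{B(i_0,\ell/2)}F^2)^{1/2}$. This norm is translation invariant, and enlarging the radius to $3\ell$ costs only a constant. Since $\sum_i\Gamma(i)\le C\log R$, \eqref{repr} yields
\[
N(\Omega_g)\le M^C\ell^{-1}N(\Omega_g)+M^C\ell^C\big(N(\beta)+R^{-1/2}N(\Omega_g)\big).
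\]
Take for $\ell$ a large power of $M$ and absorb the terms $N(\Omega_g)$. As $N$ and $\|\cdot\|_s$ are equivalent up to $\ell^C$, the first claim follows.

\emph{Step 4: the Lipschitz bound.}
Let $f_0=f_1=f$, and write $U(y)=\sum_{|i-y|\le CM}(\Omega_g(i)+\beta(i))$. We first bound the flux through an edge:
\begin{equation}\label{flux}
A_{yy'}|g(y)-g(y')|\le M^CU(y).
\end{equation}
This is clear if $|y-y'|\ge1/M$. Otherwise assume $g(y)>g(y')$, and let $Z$ be the component of $y$ in the graph joining points at distance less than $1/M$. It has at most $M$ points. Let $\zeta$ be the indicator of $\{z\in Z:g(z)\ge g(y)\}$. Edges inside $Z$ contribute nonnegative terms to $A(g,\zeta)$. Edges leaving $Z$ have length at least $1/M$, so they contribute at most $M^CU(y)$ in absolute value. Since also $|A(g,\zeta)|\le U(y)$, \eqref{flux} follows.

Now let $y,y'\in Y$ be arbitrary with $\delta=|y-y'|\le1$. By \eqref{reg}, their cells contain balls of radius $\varrho=M^{-C}$. Consider the convex function
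\[
F(x)=\tfrac12|x-y|^2-f(y)-\min_{z\in Y}\big(\tfrac12|x-z|^2-f(z)\big)\ge0.
\]
It vanishes on $C_y$. On $C_{y'}$ it equals an affine function of slope $\delta$ which is nonpositive on $C_y$. So $F\le CM\delta$ on the convex hull of the two balls.

It follows that $|T_f-y|=|\nabla F|\le M^C\delta$ on the convex hull $V$ of the two concentric balls of radius $\varrho/2$. Every facet meeting the interior of $V$ therefore belongs to an edge of length at most $M^C\delta$. By \eqref{flux}, the variation of $\bar g$ in $V$ is at most $M^C\delta\,U(y)$, after enlarging the constant in the definition of $U$. Integrating along the segments parallel to the axis of $V$ shows that this variation is at least $c\varrho^{d-1}|g(y)-g(y')|$. Hence $|g(y)-g(y')|\le M^C\delta\,U(y)$, which proves the second claim.
\end{proof}

The second estimate measures the smoothness of an integral over a moving polytope.

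\begin{Lemma}\label{poly}
Let $0\le m<N\le d$, and let
\[
\Pi(t)=\{x\in\R^N:\alpha_i(t)\cdot x\le\beta_i(t),\ i\in I\},\qquad V(t)=\int_{\Pi(t)}w(t,x)\,dx.
\]
Here $I$ is finite, $\alpha_i,\beta_i,w$ are smooth, and $w$ is supported in $|x|\le D$, with $D\ge2$. Assume that any $m+1$ or fewer of the $\alpha_i(0)$ are linearly independent. Then $V$ is $C^m$ near $t=0$.

Assume further that $t$ is real, that $|I|\le D$, and that $\alpha_i,\beta_i,w$ and their derivatives up to order $m$ are bounded by $D$ at $t=0$. Then
\[
|V^{(m)}(0)|\le D^C\sum_{j=0}^m\ \sum_{i_1,\dots,i_j\text{ distinct}}\ \prod_{l=1}^jh_l^{-(m+1-l)},
\]
where $h_l$ is the minimum of $1$ and the distance from $\alpha_{i_l}(0)$ to the span of $\alpha_{i_1}(0),\dots,\alpha_{i_{l-1}}(0)$.
\end{Lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Let $e_i=\alpha_i(0)/|\alpha_i(0)|$. The $i$th hyperplane is the graph $x=x'+\sigma_i(t,x')e_i$ over $e_i^\perp$, where $\sigma_i=(\beta_i-\alpha_i\cdot x')/(\alpha_i\cdot e_i)$. Then
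\[
\partial_tV=\int_{\Pi(t)}\partial_tw\,dx+\sum_i\int_{\Pi_i(t)}w(t,x'+\sigma_ie_i)\,\partial_t\sigma_i\,dx',
\]
where $\Pi_i(t)\subset e_i^\perp$ is obtained by substituting the graph into the other constraints. At $t=0$ the normals of $\Pi_i$ are the projections of the other $\alpha_{i'}(0)$ onto $e_i^\perp$, so any $m$ of them are independent. By induction, $\partial_tV$ is $C^{m-1}$.

For the bound, we may ignore the hyperplanes that miss $\{|x|\le D\}$ at $t=0$. For the others, put $h_1=\min(1,|\alpha_i(0)|)$ and $t=h_1t'$. In the variable $t'$, the function $\sigma_i$ and the coefficients of $\Pi_i$ have derivatives bounded by $D^C$. Returning to $t$ costs $h_1^{-1}$ for $\partial_t\sigma_i$ and $h_1^{-(m-1)}$ for the remaining derivatives. The induction hypothesis supplies the factors with $l\ge2$, and it also bounds the first integral.
\end{proof}

\section{Regularity of screened potentials}\label{sec:screen}
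An optimal potential feels distant sample points through the slowly decaying Green function. In this section we remove that dependence by penalizing averages of the potential at a scale $r$ slightly below $R$. We call the resulting problem \emph{screened}.

Fix a small $\theta>0$ and put $r=R^{1-\theta}$. We write $X\lesssim X'$ if $X\le C'R^{C\theta}X'$. Here $C$ depends only on $d$, while $C'$ may also depend on $\theta$, on integrability exponents and, later, on $P$ and $Q$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. All bounds are uniform in $k\ge(\log R)^2$.

Let $Y$ be a Poisson process of unit intensity on $\T_R$, and let $\eta=\sum_{\xi\in Y}\omega_\xi\delta_\xi$, with independent marks as in \eqref{xu}. Put $\varrho=(\log R)^2$. Let $\cE$ be the event that all marks lie in $[\frac12,2]$, every unit ball contains at most $\varrho$ points, and
\[
|\eta(\T_R)-R^d|\le\varrho R^{d/2},\qquad\|K_\varrho*\eta-1\|_\infty\le\tfrac12,\qquad\|G*\eta\|_\infty+\|\nabla G*\eta\|_\infty\le\varrho.
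\]
Since $\int G^2\le C\log R$ for $d\ge4$, Bernstein's inequality and a union bound over a fine net show that $\cE^c$ has negligible probability. On $\cE$, Lemma~\ref{gap}(i) applied to $K_\varrho*K*\eta$ shows that $\eta$ is within $W_\infty$ distance $C\varrho$ of a constant density.

A \emph{deformation} is a triple $a=(a_1,a_2,a_3)$ of smooth objects on $\T_{R/r}$: a vector field, a function, and a kernel $a_3(z,x)$ that vanishes for $|z-x|>2$. Let $\|a\|$ be the sum of their $C^{3d}$ norms. For $\|a\|\le1/r$ we define
\begin{gather*}
\Psi(\xi)=\xi+ra_1(\xi/r),\qquad\Phi(y)=\tfrac12|y|^2+r^2a_2(y/r),\qquad c_a(x,\xi)=D_\Phi(\Psi\xi,\Psi x),\\
\cK u(z)=r^{-d}\int\big[K\big(\tfrac{x-z}r\big)+a_3\big(\tfrac zr,\tfrac xr\big)\big]u(x)\,dx.
\end{gather*}
The screened problem asks for $g:Y\to\R$ such that
\begin{equation}\label{scr}
u(x)=\min_{\xi\in Y}\big(c_a(x,\xi)-g(\xi)\big),\qquad\lambda=r^{-2}\cK^*\cK u,\qquad\int_{C_\xi}(1-\lambda)\,dx=\omega_\xi\quad(\xi\in Y),
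\end{equation}
where $C_\xi$ is the set on which $\xi$ attains the minimum.

Put $\Theta=\nabla\Phi\circ\Psi$. Then $\Theta(C_\xi)$ is the Laguerre cell of $\Psi\xi$ for the weights $\psi_\Phi(\Psi\xi)+g(\xi)$. The maps $\Theta$ and $\Psi$ move points by at most $C$, and their Jacobian matrices are within $C/r$ of the identity. We apply the results of Sections~\ref{sec:prelim} and~\ref{sec:lag} through these changes of variables.

\begin{Lemma}\label{exist}
On $\cE$, problem \eqref{scr} has exactly one solution with $\lambda<1$. The function $g$ is $O(\log^3R)$-Lipschitz, $|g|+|u|\lesssim1$, and $|\lambda|\lesssim R^{-2}$.
\end{Lemma}
\begin{proof}
For $\sigma\in L^2(\T_R)$ put $\lambda_\sigma=r^{-2}\cK^*\sigma$. Consider the convex set of those $\sigma$ with $\|\sigma\|_{L^2}\le R^{d/2+1/4}$ and $\int(1-\lambda_\sigma)=\eta(\T_R)$. On this set $|\lambda_\sigma|\le R^{-3/2}$. It contains a constant function $\sigma_0$ with $|\sigma_0|\lesssim1$.

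Let $\mathcal C(\sigma)$ be the optimal $c_a$-cost between $(1-\lambda_\sigma)\,dx$ and $\eta$, with potentials $(u_\sigma,g_\sigma)$ and map $T$. By Lemmas~\ref{gap}(i) and~\ref{sup}, $|Tx-x|\le C\log^3R$. The potentials are therefore $O(\log^3R)$-Lipschitz. Expand the identity
\[
G*\eta(z)=\int G(Tx-z)(1-\lambda_\sigma(x))\,dx
\]
to first order in $Tx-x=-\nabla u_\sigma+O(M/r)$. We have $\int G=0$, $\int|G|\le CR^2$, $\int|\nabla G|\le CR$ and $|\nabla^2G|\le C\Gamma$. It follows that
\begin{equation}\label{oscu}
\osc u_\sigma\lesssim1+R^2\|\lambda_\sigma\|_\infty.
\end{equation}

Let $\sigma$ minimize the strictly convex functional $\mathcal C(\sigma)+\frac12r^{-2}\|\sigma\|_{L^2}^2$ on the above set. By duality,
$\mathcal C(\sigma)\ge\mathcal C(\sigma_0)-r^{-2}\langle\cK u_{\sigma_0},\sigma-\sigma_0\rangle$.
By \eqref{oscu} we may normalize $|u_{\sigma_0}|\lesssim1$. Comparing with $\sigma_0$ gives $\|\sigma\|_{L^2}\lesssim R^{d/2}$, so the norm constraint is inactive.

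The first order condition then reads $\sigma=\cK u_\sigma$, for a suitable choice of the additive constant in $u_\sigma$. This is \eqref{scr}, and the bounds follow from \eqref{oscu}. Conversely, for any solution with $\lambda<1$, the function $\cK u$ minimizes the same functional among all $\sigma$ with $\lambda_\sigma\le1$ and the right mass. This gives uniqueness.
\end{proof}

We set $g,u,\lambda$ equal to zero outside $\cE$.

For any $g$, define $u$ and $\lambda$ by the first two formulas in \eqref{scr}, and put
\[
\cF(a,g)(\zeta)=\sum_\xi\zeta(\xi)\int_{C_\xi}(1-\lambda)\,dx.
\]
Given $g_0,g_1$, form $A$ and $\bar g$ as in Section~\ref{sec:lag}, interpolating linearly both the weights and the densities. Since $u_1-u_0=-\overline{g_1-g_0}$, formula \eqref{hess} gives
\begin{equation}\label{diff}
\cF(a,g_1)-\cF(a,g_0)=B(g_1-g_0,\cdot),\qquad B(g,\zeta):=A(g,\zeta)+r^{-2}\langle\cK\bar g,\cK\bar\zeta\rangle.
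\end{equation}
When $g_0=g_1$, the form $B$ is the derivative $D_g\cF$. We write $[g]=\Omega_g+R^{-1}|g|$.

\begin{Lemma}\label{slin}
Under \eqref{reg}, we have $\sum_\xi\zeta(\xi)^2\le M^Cr^2B(\zeta,\zeta)$ for every $\zeta$. Moreover, for $1\le s\le\infty$,
\[
\|[g]\|_s\lesssim D_s:=\sup\{R^{-d}B(g,\zeta):\|[\zeta]\|_{s'}\le1\}.
\]
If $g_0=g_1$, then also $\|\Lip_g\|_s\lesssim D_s$.
\end{Lemma}
\begin{proof}
On $B(z,3r)$, the discrete Poincar\'e inequality bounds the squared $\ell^2$ distance from $\zeta$ to a constant by $M^Cr^2\sum_{B(z,4r)}\Omega_\zeta^2$. Since $\cK1\ge\frac12$, the constant is controlled by this distance and by $\cK\bar\zeta(z)$. Integrating in $z$ and using \eqref{poinc} gives the first claim, and with it the case $s=2$.

Subtracting the mean of $\zeta$ does not change $A(g,\zeta)$, and makes $\|[\zeta]\|_{s'}\le C\|\Omega_\zeta\|_{s'}$. Also $\|\cK^*\cK\bar g\|_\infty\lesssim\|\,|g|\,\|_1$. So the supremum in Proposition~\ref{lin} is
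\[
\lesssim D_s+R^{-1}\|\,|g|\,\|_1.
\]
For $s\ge2$ the last term is $\lesssim D_2\le D_s$. Proposition~\ref{lin} and the Poincar\'e inequality on the torus then bound $\|[g]\|_s$. The case $s<2$ follows by duality, as $B$ is symmetric and invertible. The last display is now $\lesssim D_s$ for every $s$, and Proposition~\ref{lin} gives the Lipschitz bound.
\end{proof}

For $O(\log^3R)$-Lipschitz $g$, equation \eqref{scr} at $\xi$ involves only the ball $B(\xi,5r)$. It therefore makes sense for functions defined locally.

\begin{Lemma}\label{local}
(i) Work on $\cE$. Let $g'$ be an $O(\log^3R)$-Lipschitz function on $Y\cap B(0,R/7)$ with $|g'|\lesssim1$, which solves \eqref{scr} at the points of $B(0,R/8)$. Then $g-g'$ is uniformly negligible on $B(0,R/10)$.

(ii) For every $x$ and $s<\infty$, $(\E|\lambda(x)-\E\lambda(x)|^s)^{1/s}\lesssim R^{-d/2}$.
\end{Lemma}
\begin{proof}
(i) Put $\tilde g=g-g'$. By \eqref{diff}, $B(\tilde g,\zeta)=0$ for $\zeta$ supported in $B(0,R/9)$. The proof of the first inequality in Lemma~\ref{slin} is local, so it applies to such $\zeta$.

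Let $\ell\ge10r$, and let $\chi$ be a cutoff between $B(0,\varrho')$ and $B(0,\varrho'+\ell)$, where $\varrho'+2\ell\le R/9$. Write $E(\varrho')=\sum_{B(0,\varrho')}\tilde g^2$. The commutator of $\cK$ with $\chi$ has norm at most $Cr/\ell$. Together with \eqref{ims}, this gives
\[
E(\varrho')\le M^Cr^2\big(B(\chi\tilde g,\chi\tilde g)-B(\tilde g,\chi^2\tilde g)\big)\le M^C\frac r\ell\,E(\varrho'+2\ell).
\]
Choose $\ell/r$ to be a power of $M$ for which the factor is at most $\frac12$. We can then iterate $R^\theta M^{-C}$ times between the radii $R/10$ and $R/9$.

(ii) Let $\eta'$ be obtained by resampling $\eta$ in a unit cube, and suppose both lie in $\cE$. Extend each solution to the union of the supports by $g(\xi)=\min_x(c_a(x,\xi)-u(x))$. This leaves $u$ unchanged and gives the new points nonempty cells of volume zero. Thus \eqref{reg} holds, and
\[
B(g'-g,\zeta)=\int\zeta\,d(\eta'-\eta).
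\]
Hence $D_1\lesssim R^{1-d}$. Lemma~\ref{slin} gives $\|\,|g'-g|\,\|_1\lesssim R^{2-d}$, and so $|\lambda'-\lambda|\lesssim R^{-d}$. Now apply Burkholder's inequality to the martingale that reveals the $R^d$ cubes one at a time.
\end{proof}

We come to the central estimate. For a smooth $w$ on $\T_{R/r}$, consider
\[
O_0(a)=\E\lambda(0),\qquad O_1(a;w)=\E\,r^{-d}\!\int w(x/r)u(x)\,dx,\qquad O_2(a;w)=\E\,r^{-d}\sum_\xi\omega_\xi w(\xi/r)g(\xi).
\]

\begin{Theorem}\label{smooth}
There are polynomials $\cP_0(a)$, $\cP_1(a;w)$, $\cP_2(a;w)$ of degree at most $d-3$ in $a$, the last two linear in $w$, such that for $\|a\|\le1/r$,
\[
|O_0-\cP_0|\lesssim R^{-1}\|a\|^{d-2},\qquad|O_1-\cP_1|+|O_2-\cP_2|\lesssim R\,\|w\|_{C^d}\|a\|^{d-2}.
\]
The multilinear forms defining $\cP_0$ have norms $\lesssim R^{-1}$, and those defining $\cP_1,\cP_2$ have norms $\lesssim R\|w\|_{C^d}$. The polynomials are invariant under the reflection $x\mapsto-x$, applied to $a$ and $w$.
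\end{Theorem}
\begin{proof}
We work on $\cE$, which does not depend on $a$. Let $m\le d-2$.

\emph{Step 1: degenerate configurations.}
Put $X_0=X_1=1$, and for $m\ge2$
\[
X_m(i)=1+\sum_{j=2}^m\ \sum_{y_0,\dots,y_j}\ \prod_{l=2}^jd_l^{-(m+1-l)}.
\]
The inner sum is over distinct points of $\Psi Y\cap B(i,CM)$, and $d_l$ is the minimum of $1$ and the distance from $y_l$ to the affine span of $y_0,\dots,y_{l-1}$.

That span has codimension $d+1-l$. If $s\ge1$ and $s(m-1)<d-1$, then $s(m+1-l)<d+1-l$ for all $l\ge2$. The process $\Psi Y$ is Poisson with bounded intensity, and the sum has at most $M^C$ terms. Integrating successively in $y_j,\dots,y_0$ in Mecke's formula gives
\begin{equation}\label{mom}
\E\big[X_m(i)^s\mathbf 1_\cE\big]\lesssim1\qquad\text{if }\ \frac{m-1}{d-1}<\frac1s\le1.
\end{equation}

We also need general position along a whole segment $\{ta:0\le t\le1\}$. The volume of a simplex on $d$ nearby points of $\Psi Y$ is Lipschitz in $t$. At a fixed $t$, the same integration shows that some such volume is below $\delta$ with probability $O(\delta^{3/2})$. Take a union bound over $O(1/\delta)$ times and let $\delta\to0$. Almost surely, any $d$ nearby points remain affinely independent for all $t$.

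\emph{Step 2: derivatives of the equation.}
For a direction $e=(\dot a,\dot g)$, put $|e|(i)=\|\dot a\|+\Lip_{\dot g}(i)+R^{-1}|\dot g|(i)$. Let $(\vartheta_i)$ be a smooth partition of unity subordinate to the lattice. We claim that, at a solution and for any $v$ with $\|v\|_{C^d}\le1$,
\begin{equation}\label{cell}
\Big|D^m\Big(\int_{C_\xi}\vartheta_iv\,dx\Big)(e_1,\dots,e_m)\Big|\lesssim X_m(i)\prod_{l=1}^m|e_l|(i).
\end{equation}
The same holds with an extra factor $R$ if the integrand is multiplied by $c_a(x,\xi)-g(\xi)$.

By polarization, it suffices to consider one direction with $|e|(i)=1$. In the variable $\tilde x=\Theta x-\Theta i$, the cell is defined by
\[
\tilde x\cdot\frac{\Psi\xi'-\Psi\xi}{|\xi'-\xi|}\le\frac{c_a(i,\xi')-c_a(i,\xi)-g(\xi')+g(\xi)}{|\xi'-\xi|},\qquad\xi'\ne\xi,
\]
and only points within $CM$ of $i$ matter. These coefficients and the transformed weight involve $a$ only through derivatives of $a_1$ and $\nabla a_2$, integrated over distances $O(M)$. They involve $g$ only through difference quotients. Their derivatives in the direction $e$ are thus bounded by $M^C$.

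Lemma~\ref{poly} now applies, with $h_1\ge\frac12$ and $h_l\ge d_l/(CM)$ for $l\ge2$. This proves \eqref{cell}. It also shows that $\cF$ is $C^{d-2}$ on finite-dimensional spaces of parameters.

The kernel of $r^{-2}\cK^*\cK$ and its derivatives are $O(r^{-2-d})$. Summing the second form of \eqref{cell} over $\xi$ and $i$, we get
\begin{equation}\label{dlam}
\|D^m\lambda(e_1,\dots,e_m)\|_{C^d}\lesssim R^{-1}\Big\|X_m\prod_l|e_l|\Big\|_1.
\end{equation}
The sum $\sum_\xi\int_{C_\xi}\vartheta_i$ is constant. So in the derivatives of $\sum_\xi\zeta(\xi)\int_{C_\xi}\vartheta_i$ we may subtract a constant from $\zeta$, and only $\Omega_\zeta(i)$ appears. For the part of $\cF$ containing $\lambda$ we use Leibniz's rule, \eqref{cell} and \eqref{dlam}. Altogether, for $m\ge1$,
\begin{equation}\label{dF}
|D^m\cF(e_1,\dots,e_m)(\zeta)|\lesssim\sum_i[\zeta](i)\sum_{I\subset\{1,\dots,m\}}X_{|I|}(i)\prod_{l\in I}|e_l|(i)\ \Big\|X_{m-|I|}\prod_{l\notin I}|e_l|\Big\|_1.
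\end{equation}

\emph{Step 3: derivatives of the solution.}
By the implicit function theorem and uniqueness, the solution $g_t$ for the deformation $ta$ is $C^{d-2}$ in $t\in[0,1]$. Put $e^1=(a,\partial_tg_t)$, and $e^m=(0,\partial_t^mg_t)$ for $m\ge2$. We prove by induction that
\begin{equation}\label{ind}
\Big(\E\big[\|\,|e^m|\,\|_s^s\mathbf 1_\cE\big]\Big)^{1/s}\lesssim\|a\|^m\qquad\text{if }\ \frac{m-1}{d-1}<\frac1s\le1.
\end{equation}
For $m=1$ we have $B(\partial_tg_t,\cdot)=-D\cF(a,0)$, where $(a,0)$ denotes a direction. So \eqref{dF} and Lemma~\ref{slin} apply directly.

For $m\ge2$, Fa\`a di Bruno's formula expresses $B(\partial_t^mg_t,\cdot)$ as a linear combination of terms $D^j\cF(e^{m_1},\dots,e^{m_j})$, with $j\ge2$ and $m_1+\dots+m_j=m$. In \eqref{dF}, the critical reciprocal exponents given by \eqref{mom} and by the induction hypothesis add up to at most
\[
\frac{j-1}{d-1}+\sum_{l=1}^j\frac{m_l-1}{d-1}=\frac{m-1}{d-1}.
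\]
H\"older's inequality and Lemma~\ref{slin} give \eqref{ind}.

\emph{Step 4: conclusion.}
We may take $s=1$ for every $m\le d-2$. The same use of H\"older's inequality, with \eqref{cell} and \eqref{dlam}, bounds the $m$th derivatives in $t$ of the random variables defining the $O_i$. In $L^1$ they are $\lesssim R^{-1}\|a\|^m$ for $O_0$, and $\lesssim R\|w\|_{C^d}\|a\|^m$ for $O_1$ and $O_2$.

Let $\cP_i$ be the expectation of the Taylor polynomial at $a=0$. The integral form of the remainder gives the error bounds, and polarization bounds the multilinear forms. Reflection invariance follows from that of $K$, of $\cE$ and of the law of $\eta$.
\end{proof}

\section{Expansion of the bias}\label{sec:bias}
We first treat a Poisson sample. For $\nu>0$ put $h=\nu^{-1/d}$. Let $\mu=\nu^{-1}\sum_y\omega_y\delta_y$, where the points form a Poisson process of intensity $\nu P$ on $\T^d$. Write $|\mu|$ for the total mass, and $F(h)=\E S(\mu,|\mu|Q)$. In this section multiplicative constants may depend on $P$ and $Q$.

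\begin{Proposition}\label{pois}
For large $R$ with $(\log R)^2\le k$, there is an even polynomial $\Pi_R$ of degree at most $2d$, with $\Pi_R(0)=S(P,Q)$, such that
\[
|F(h)-\Pi_R(h)|\lesssim R^{-d-1}\qquad\text{for }\ \tfrac1{100}R^{-2-2\theta}\le h\le R^{-2-2\theta}.
\]
\end{Proposition}
\begin{proof}
\emph{Step 1: local charts.}
Let $\Phi\in\cV$ be smooth and uniformly convex. For $z\in\T^d$ put
\[
\kappa(z)=\big(p(z)^{-2}\det\nabla^2\Phi(z)\big)^{1/d},\qquad L(z)=\kappa(z)^{1/2}\,\nabla^2\Phi(z)^{-1/2}.
\]
Then $p\det L=1$ and $L^\top\nabla^2\Phi\,L=\kappa I$.

Let $\hat\cK$ be the operator on $L^2(\nu P)$ with kernel
\[
r^{-d}\big(\kappa(z')h^2\big)^{-1/2}K\big(L(z')^{-1}(y-z')/(rh)\big).
\]
The global version of \eqref{scr} is
\begin{equation}\label{glob}
\hat u(y')=\min_y\big(D_\Phi(y,y')-\hat g(y)\big),\qquad\hat\lambda=r^{-2}\hat\cK^*\hat\cK\hat u,\qquad\int_{\hat C_y}(1-\hat\lambda)\,dP=\mu(\{y\}),
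\end{equation}
where $\hat C_y$ is the set on which the sample point $y$ attains the minimum.

Let $\Psi_z$ be the inverse, near $0$, of the map
\[
v\mapsto\Big(\int_0^{v_1}\frac{p(z+L(z)(t,v_2,\dots,v_d))}{p(z)}\,dt,\ v_2,\dots,v_d\Big).
\]
The chart $y_z(\xi)=z+L(z)\Psi_z(h\xi)$ turns $\nu P$ into Lebesgue measure. Write $\hat g=\kappa(z)h^2g$ and $\hat u=\kappa(z)h^2u$. In this chart \eqref{glob} takes the form \eqref{scr}, with map and convex function
\[
\xi\mapsto h^{-1}\Psi_z(h\xi),\qquad v\mapsto\frac{D_\Phi(z+hL(z)v,z)}{\kappa(z)h^2},
\]
and with kernel $r^{-d}(\kappa(z)/\kappa(z'))^{1/2}K(L(z')^{-1}(y-z')/(rh))$, where $z'$ and $y$ are read in the chart.

On $B(0,R)$, these three objects differ from the undeformed ones by $O(hR^2)$, $O(hR^3)$ and $O(hRr^{-d})$. Multiply the differences by $\chi(\cdot/R)$, where $\chi$ is a radial cutoff between $B(0,\frac15)$ and $B(0,\frac14)$; for the kernel, do so in the first variable. This defines a deformation $a(z,\Phi,h)$.

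Put $\tau=hR^{1+2\theta}$. By Taylor's formula, $a$ is a smooth function of $(z,\tau)$ for small $|\tau|$ and vanishes at $\tau=0$. All its derivatives are bounded in $\|\cdot\|$, uniformly in $R$. This remains true if $\Phi$ depends smoothly on $\tau$ with uniform bounds. In the range of the proposition, $\tau\le1/R$, so $\|a\|\le C/R\le1/r$. Replacing $h$ by $-h$ reflects $a$.

The \emph{model at $z$} is the solution of \eqref{scr} with this deformation. Its points are those of the sample in $B(0,R/5)$, completed by an independent marked Poisson process on the rest of $\T_R$. It solves \eqref{glob} at the points of $B(0,R/6)$.

\emph{Step 2: choice of $\Phi$.}
Let $q_\Phi=q(\nabla\Phi)\det\nabla^2\Phi$ be the density of $(\nabla\Phi^*)_\#Q$, and put $\Lambda_{\Phi,\tau}(z)=\cP_0(a(z,\Phi,h))$. By Theorem~\ref{smooth}, $\Lambda$ is even in $\tau$, with derivatives bounded uniformly in $R$. At $\tau=0$ it is a small constant that does not depend on $\Phi$.

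We look for $\Phi_\tau=\Phi_0+\sum_{0<j<2d}\tau^j\Phi_j$ and a scalar polynomial $m_\tau$ such that
\begin{equation}\label{macro}
(1-\Lambda_{\Phi_\tau,\tau})\,p=m_\tau\,q_{\Phi_\tau}+O(\tau^{2d}).
\end{equation}
At order zero this only determines $m_0$, since $q_{\Phi_0}=p$. At order $j$ it reads
\[
m_0\operatorname{div}\big(p\,(\nabla^2\Phi_0)^{-1}\nabla\Phi_j\big)+m_jp=F_j,
\]
where $m_j$ is the $j$th coefficient of $m_\tau$ and $F_j$ is a smooth function determined by the lower orders. Taking $m_j=\int F_j$, we can solve for a periodic $\Phi_j$ of mean zero. Elliptic regularity bounds every $C^l$ norm of $\Phi_j$ uniformly in $R$. By induction, the odd orders vanish. From now on $\Phi=\Phi_\tau$.

\emph{Step 3: gluing.}
Take a grid of centers in $\T^d$ with mesh of order $rh$. Call an outcome \emph{good} if all the models at these centers lie in $\cE$ and no two sample points are within distance $\nu^{-3}$. The complement has probability at most $\nu^{-2}$.

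At each sample point, define $\hat g$ from the model at the nearest center. Define $\hat u$ and $\hat\lambda$ by the first two formulas in \eqref{glob}. On outcomes that are not good, set all three to zero.

If two centers are within distance $Crh$, the transition between their charts is the identity up to $O(r)$ on $B(0,R)$. Lemma~\ref{local}(i) therefore applies to their models. Also $|\hat g|\lesssim h^2$ and $D_\Phi(y,y')\ge c|y-y'|^2$, so distant points never attain the minimum in \eqref{glob}.

Hence, for any fixed $z$, the triple $(\hat g,\hat u,\hat\lambda)$ agrees with the model at $z$ on $B(z,Crh)$, up to negligible errors. This holds on the good outcomes for which that model lies in $\cE$.

Let $\mu'$ give mass $\int_{\hat C_y}(1-\hat\lambda)\,dP$ to each sample point $y$. The points are $\nu^{-3}$-separated, so a negligible change of weights moves every facet by a negligible distance. Thus $\mu'-\mu$ is negligible in total variation on good outcomes.

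\emph{Step 4: the glued potential is almost optimal.}
Let $\tilde\lambda(y)$ be the value at $y$ of the function $\lambda$ of the model at the nearest center. By Step 3 and Theorem~\ref{smooth},
\[
|\E\tilde\lambda-\Lambda_{\Phi,\tau}|\lesssim R^{1-d}.
\]
With \eqref{macro}, this gives on good outcomes
\begin{equation}\label{defect}
\big\|(1-\hat\lambda)p-m_\tau q_\Phi+(\tilde\lambda-\E\tilde\lambda)p\big\|_\infty\lesssim R^{1-d}.
\end{equation}

The field $W=(\tilde\lambda-\E\tilde\lambda)p$ is bounded and has range of dependence $CRh$. By Lemma~\ref{local}(ii), all its $L^s$ norms are $\lesssim R^{-d/2}$. Cut $\T^d$ into cubes of side of order $Rh$, and apply the Marcinkiewicz--Zygmund inequality to boundedly many independent families of cubes. The kernel of $\nabla\Delta^{-1}$ is $O(|y|^{1-d})$. So, in every $L^s$,
\[
\Big|\int W\Big|\lesssim R^{-d/2}(Rh)^{d/2}\le R^{-d},\qquad|\nabla\Delta^{-1}W(y)|\lesssim R^{-d/2}Rh\le R^{-1-d/2}.
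\]
The function $\nabla\Delta^{-1}W$ is H\"older continuous with a bounded constant. Markov's inequality on a net of polynomial size shows that both bounds hold, uniformly in $y$, outside an event of probability $\nu^{-2}$.

Integrating \eqref{defect} gives $\big||\mu'|-m_\tau\big|\lesssim R^{1-d}$. Since $d\ge4$, we have $R^{1-d}\le R^{-1-d/2}$. Lemma~\ref{gap}(i) now yields
\[
W_\infty\big((1-\hat\lambda)p,\ |\mu'|\,q_\Phi\big)\lesssim R^{-1-d/2}.
\]
The map $\nabla\Phi$ is Lipschitz, so the same bound holds between $\rho=(\nabla\Phi)_\#((1-\hat\lambda)P)$ and $|\mu'|Q$.

By construction, $\psi_\Phi+\hat g$ and $\varphi_\Phi+\hat u\circ\nabla\Phi^*$ are optimal potentials for $\mu'$ and $\rho$. Apply Lemma~\ref{gap}(ii), and then replace $\mu'$ by $\mu$. Outside an event of probability $2\nu^{-2}$,
\[
\Big|S(\mu,|\mu|Q)-\int(\psi_\Phi+\hat g)\,d\mu-|\mu|\Big(\int\varphi_\Phi\,dQ+\int\hat u\,q_\Phi\Big)\Big|\lesssim R^{-d-2}.
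\]

\emph{Step 5: taking expectations.}
The exceptional event contributes $O(\nu^{-1})$. Moreover $\E\mu=P$, and
\[
\E\Big|(|\mu|-1)\int\hat u\,q_\Phi\Big|\lesssim\nu^{-1/2}h^2\le R^{-d-2}.
\]
Insert $1=\int K_{rh}(y-z)\,dz$ in the integrals of $\hat g$ and $\hat u$, and use the model at $z$. Define test functions by
\[
w_z(\xi/r)=K\big((y_z(\xi)-z)/(rh)\big),\qquad w_z'(\xi/r)=w_z(\xi/r)\,(q_\Phi/p)(y_z(\xi)).
\]
Since $\nu h^d=1$, we obtain, up to an error $\lesssim R^{-d-2}$,
\[
F(h)=\int\psi_\Phi\,dP+\int\varphi_\Phi\,dQ+h^2\int\kappa(z)\big[O_1(a;w'_z)+O_2(a;w_z)\big]\,dz,\qquad a=a(z,\Phi,h).
\]
By Theorem~\ref{smooth}, replacing $O_i$ by $\cP_i$ costs $\lesssim h^2R\cdot R^{2-d}\le R^{-d-1}$.

The test functions depend smoothly on $(z,\tau)$ with uniform bounds, and they are reflected when $\tau$ changes sign. After the replacement, the right-hand side is therefore a smooth even function of $\tau$. Its derivatives are $\lesssim R$, and its value at $\tau=0$ is $S(P,Q)$. Let $\Pi_R$ be its Taylor polynomial of degree $2d$, written in the variable $h$. Since $\tau\le1/R$, the remainder is $\lesssim R^{-2d}$.
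\end{proof}

The coefficients of $\Pi_R$ could a priori grow with $R$. A comparison of neighboring scales shows that those which matter converge.

\begin{proof}[\textbf{Proof of Theorem~\ref{bias}}]
Choose $\theta$ so small that the error in Proposition~\ref{pois} is $O(h^\gamma)$, where $\gamma=(d+1)/2-d\varepsilon$. Note that $d/2<\gamma<(d+1)/2$.

Apply the proposition with $R_i=2^i$, for all large $i$ such that $(\log R_i)^2\le k$. Put $h_i=R_i^{-2-2\theta}$, and let $b_{j,i}$ be the coefficient of $h^{2j}$ in $\Pi_{R_i}$. The polynomials $\Pi_{R_i}$ and $\Pi_{R_{i+1}}$ both approximate $F$ on $[h_i/100,h_i/8]$. Their degrees are bounded, so
\[
|b_{j,i+1}-b_{j,i}|\le Ch_i^{\gamma-2j}.
\]
For $j\le J$ we have $2j\le d/2<\gamma$, and these differences are summable. Let $b_j$ be the last or the limiting value of $b_{j,i}$. For $j>J$ we have $2j>\gamma$, and summation gives $|b_{j,i}|\le Ch_i^{\gamma-2j}$. Thus, with constants independent of $k$,
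\begin{equation}\label{Fexp}
F(h)=S(P,Q)+\sum_{j=1}^Jb_jh^{2j}+O(h^\gamma)
\end{equation}
for all small $h\ge c\,e^{-2\sqrt k}$.

It remains to pass to a fixed sample size. Let $s_n=\E S(P_n,Q_{kn})$, and let $N$ be a Poisson variable with mean $\nu$. Normalized Gamma weights are independent of their sum, so \eqref{xu} gives
\[
F(\nu^{-1/d})=\E[Ns_N]/\nu=\E s_{N+1}.
\]
The sequence $s_n$ is bounded. It is also nonincreasing, because $S$ is jointly convex and $(P_{n+1},Q_{k(n+1)})$ is the average of the $n+1$ pairs obtained by deleting one $X_i$ together with a group of $k$ points of the second sample. With $\nu_\pm=n\pm\sqrt n\log n$, Poisson tail bounds give
\[
F(\nu_+^{-1/d})-O(n^{-1})\le s_n\le F(\nu_-^{-1/d})+O(n^{-1}).
\]
If $(\log n)^2\le k$, then \eqref{Fexp} applies to both sides. Replacing $\nu_\pm$ by $n$ in the sum costs $O(n^{-1/2-2/d}\log n)$, which is smaller than the stated remainder.
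\end{proof}

\section{Implementation issues}
For $4\le d\le7$ a single extrapolation step suffices. In the one-sample problem with $n$ even,
\[
\hat S=\frac{2^{2/d}T_1-T_2}{2^{2/d}-1},
\]
where $T_1=S(P_n,Q)$ and $T_2$ is the average cost of the two halves of the sample. In general, the one-sample estimator requires $(J+1)(J+2)/2$ semidiscrete problems, and the two-sample estimator requires $O(\log^2n)$ discrete problems. The coefficients $b_j$ never have to be estimated. The weights $\gamma_\ell$ grow quickly with $d$, so large samples may be needed in high dimension; we have not studied this numerically.

Our results have three limitations. They concern the flat torus, and a boundary should introduce further terms in the expansion. They use only finitely many derivatives of $p$ and $q$, but we have not tracked how many. Finally, Theorem~\ref{bias} does not cover two samples of equal size, because the masses in \eqref{xu} are then not bounded below. The unequal blocks of Section~\ref{sec:clt} avoid this difficulty at no cost in asymptotic variance.

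\end{document}
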